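\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Row}{\mathsf{Row}}
\newcommand{\Col}{\mathsf{Col}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{The sixth moment of Dirichlet $L$-functions beyond the large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the sixth moment of Dirichlet $L$-functions, averaged over conductors of size $Q$ and heights of size $T$, in a range $Q\ge T^{1-\delta}$. The formula is unconditional and has all of the predicted lower order terms and a power saving. The large sieve reaches only $Q\ge T$, even for an upper bound. We split the divisor correlations beyond that point in the manner of Type II sums. They become a third moment on the space of three-dimensional lattices, which we bound by means of an effective form of Ratner's theorem.
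\end{abstract}

\maketitle

\section{Introduction}
Conrey and Keating [CK] showed heuristically how correlations of divisor-sums produce every term of the moment conjecture of [CFKRS]. The obstacle to a proof is that the Dirichlet polynomials are longer than the family over which one averages. For $\zeta$ this first happens at the sixth moment; see [N] for a conditional treatment and [FP] for recent upper bounds.

One can enlarge the family to all primitive characters of conductor about $Q$ and heights about $T$. It then has size $Q^2T$, while the polynomials in the sixth moment have length $(QT)^{3/2}$. So the large sieve [G, H] gives a sharp upper bound when $Q\ge T$. Conrey, Iwaniec and Soundararajan [CIS] obtained an asymptotic formula for bounded $T$, and their asymptotic large sieve has been developed in [CLMR, BT, CKLT]. That method also needs the polynomials to be shorter than the family. When $Q$ is smaller than $T$ by a power, we know of no asymptotic formula, even on the Generalized Riemann Hypothesis.

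Here we prove the full conjecture for $Q\ge T^{1-\delta}$. The constant $\delta>0$ is small and we do not compute it, so the case $Q=1$ of $\zeta$ itself remains far away. What is new is that the sixth moment can be evaluated with polynomials longer than the family by a power. We use an exact version of the Type II splitting of [CK], and the saving comes from Yang's effective equidistribution theorem [Y] for unipotent flows on $SL_3(\R)/SL_3(\Z)$.

Several devices are borrowed. Writing a lattice point count as an orbit average follows [EMM], bounding a triple product by norms of its factors follows [BR], and the short auxiliary average in Lemma 3 follows [V]. The divisor switch in Section 7.1 and the use of a polynomial vanishing on the poles come from [CIS]. Sawin [Sa] used the symmetry of the shifts, over function fields, to reduce all of the main terms to diagonal ones.

\section{Shifted moments}
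Let $A=\{\alpha_1,\alpha_2,\alpha_3\}$ and $B=\{\beta_1,\beta_2,\beta_3\}$, and write
$$L_A(s,\chi)=\prod_{\alpha\in A}L(s+\alpha,\chi)=\sum_n\frac{\tau_A(n)\chi(n)}{n^s}.$$
For smooth $\Psi,\psi$ supported in $[1,2]$ put
$$I_{A,B}=\sum_q\Psi\Big(\frac qQ\Big)\sums_{\chi\bmod q}\int\psi\Big(\frac tT\Big)L_A(\tfrac12+it,\chi)L_B(\tfrac12-it,\overline\chi)\,dt,$$
where the star restricts to primitive characters. Let $\phi^*(q)$ be their number. The diagonal series is
$$\mathcal B_q(A,B)=\sum_{(n,q)=1}\frac{\tau_A(n)\tau_B(n)}n=\mathcal A_q(A,B)\prod_{i,j}\zeta(1+\alpha_i+\beta_j).$$
The Euler product $\mathcal A_q$ is holomorphic and $\ll q^\epsilon$ when the shifts have real part $\ge-\frac18$. The recipe of [CFKRS] predicts that $I_{A,B}$ is close to
\begin{multline*}
\mathcal R_{A,B}=\sum_q\Psi\Big(\frac qQ\Big)\phi^*(q)\int\psi\Big(\frac tT\Big)\sum_{\substack{U\subset A,\ V\subset B\\|U|=|V|}}\Big(\frac{qt}{2\pi}\Big)^{-\sum_U\alpha-\sum_V\beta}\\
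\times\mathcal B_q(A-U+V^-,B-V+U^-)\,dt.
\end{multline*}
As in [CK], $A-U+V^-$ is $A$ with the elements of $U$ exchanged for the negatives of those of $V$. The poles of the twenty terms cancel.

\begin{theorem}
There are absolute constants $\delta,C>0$ with the following property. Let $T^{1-\delta}\le Q\le T^2$ and $\Lambda\ge1$. If the shifts have real part $O(1/\log T)$ and modulus at most $\Lambda$, then
$$I_{A,B}=\mathcal R_{A,B}+O(\Lambda^CQ^2T^{1-\delta}).$$
\end{theorem}

When the shifts vanish, the sum over $U,V$ is a polynomial of degree $9$ in $\log(qt/2\pi)$ with leading coefficient $42\mathcal A_q/9!$ (see [CFKRS]).

There are two immediate consequences. First, the large sieve gives
\begin{equation}\label{LS}
\sum_{q\le Q}\ \sums_{\chi\bmod q}\int_{-T}^T|L(\tfrac12+it,\chi)|^6dt\ll(QT)^\epsilon\,\mathcal T,\qquad\mathcal T:=Q^2T+(QT)^{3/2}.
\end{equation}
Apply Theorem 1 to the dyadic ranges with $t^{1-\delta}\le q\le t$, and \eqref{LS} to the others. This shows that $\mathcal T$ may be replaced by $Q^2T+T^{3-\delta}$.

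Second, we obtain for this family the formula of [CK] for long polynomials. Let $\Upsilon$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with Mellin transform $\tilde\Upsilon$. If $\Upsilon(n/X)$ is inserted in the series for $L_A$ and $L_B$, with $1\le X\le T^{10}$, then Mellin inversion shows that $I_{A,B}$ becomes
$$\frac1{(2\pi i)^2}\iint_{(1/\log T)}\tilde\Upsilon(w)\tilde\Upsilon(z)X^{w+z}\mathcal R_{A+w,B+z}\,dw\,dz+O(Q^2T^{1-\delta}\log^2T).$$

Throughout, $T$ is large and $\partial_y=y\,\partial/\partial y$. The absolute constant $C$ and the small constant $\epsilon$ may change from line to line. We write $\|F\|$ for the largest supremum of the derivatives of $F$ up to a sufficiently large fixed order, which may also change. A quantity is negligible if it is smaller than a sufficiently large negative power of $T$.

\section{Type II convolution sums}
For triples $\bm,\bn$ of positive integers write $m=m_1m_2m_3$ and $n=n_1n_2n_3$, and put
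$$x=\begin{pmatrix}0&m_1&n_1\\-n_2&0&m_2\\-m_3&-n_3&0\end{pmatrix},\qquad\det x=n-m.$$
Let $\omega(x,d)$ be the number of subgroups of index $d$ in $\Z^3$ that contain the columns of $x$. It is multiplicative in $d$ and vanishes unless $d\mid m-n$. Since $m_1m_2$ is a minor of $x$,
\begin{equation}\label{one}
\omega(x,d)=1\quad\text{if }d\mid m-n\text{ and }(d,m)=1.
\end{equation}
For prime $d$ such a subgroup is a direction $(M_1:M_2:M_3)$ with $(M_1,M_2,M_3)x\equiv0\bmod d$. So one cubic congruence has been split into three linear ones, as in the Type II sums of [CK].

Let $\Row_i=\partial_d+\partial_{m_i}+\partial_{n_i}$, and let $\Col_i$ be the sum of $\partial_y$ over the two variables $y$ in column $i$. Put
$$\mathsf K(a,b)=(a+2)(b+2)(a+b+3),\qquad\mathcal K=\prod_{i=1}^3(\Row_i+1)(\Col_i+1)\mathsf K(\Row_i,\Col_i).$$
The operator $\mathcal K$ will remove the main terms. Note that $\Row_i$ and $\Col_i$ annihilate $m/n$.

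\begin{theorem}
There is an absolute $\kappa>0$ with the following property. Let $Z\ge2$, let $w_0$ be smooth and supported in $[1/Z,Z]^7\times[-Z,Z]$, and put
$$w(\bm,\bn,d)=w_0\big(\bm/T,\bn/T,d/T,T\log(m/n)\big).$$
If $|\rho|\le1$ and $\rho$ has period $R\le Z$ in each variable, then
$$\sum_{\bm,\bn,d}\omega(x,d)\,\rho(\bm,\bn,d)\,\mathcal Kw(\bm,\bn,d)\ll\|w_0\|Z^CT^{4-\kappa}.$$
\end{theorem}

The sum has about $T^5$ terms. The main terms of the sixth moment correspond to $T^4$, and so does the bound from the large sieve.

Let $G=SL_3(\R)$ and $\Gamma=SL_3(\Z)$, and let $\Gamma(R)$ be the principal congruence subgroup. A \emph{flag} is a non-zero row vector $\xi$ together with a non-zero column vector $v$ such that $\xi v=0$. The group acts by $g(\xi,v)=(\xi g^{-1},gv)$. We use the coordinates
\begin{equation}\label{coord}
\xi=y\big(\sqrt T,\ \sigma,\ r\sqrt T\big),\qquad v=y'\big(-r\sqrt T-\sigma\sigma'/\sqrt T,\ \sigma',\ \sqrt T\big)^t,
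\end{equation}
and extend functions of these by zero to all flags.

\begin{theorem}
Let $\varphi(r)$ be smooth and supported in $[-1,1]$. Let $f_0(\sigma,\sigma',y,y')$ be smooth and supported in $[-Z,Z]^2\times[1/Z,Z]^2$, and put $f=\mathsf K(\partial_y,\partial_{y'})f_0$. Define
$$\theta(g)=\sum(\varphi f)\big(g(\xi,v)\big),$$
summed over the flags of primitive integral vectors in a given class modulo $R\le Z$. Then, for an absolute $\kappa>0$,
$$\int_{G/\Gamma(R)}|\theta(g)|^3\,dg\ll(\|\varphi\|\|f_0\|)^3Z^CT^{2-\kappa}.$$
\end{theorem}

This is proved in Section 4.

\subsection{Proof of Theorem 2}
We may assume $Z\le\sqrt T$, since otherwise the bound is trivial. The number $\omega(x,d)$ counts the integral factorizations $x=\Xi V$ with $\det\Xi=d$, modulo the free action $(\Xi\gamma^{-1},\gamma V)$ of $\Gamma$. The diagonal of $x$ vanishes exactly when, for each $i$, row $\xi_i$ of $\Xi$ and column $v_i$ of $V$ form a flag. In the coordinates \eqref{coord}, with $s_{ij}=(\sigma_i-\sigma_j)/(r_i-r_j)$,
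\begin{equation}\label{pair}
x_{ij}=Ty_iy_j'(r_i-r_j)\Big(1+\frac{\sigma_j's_{ij}}T\Big),\qquad d=Ty_1y_2y_3\det(1,\sigma_i,r_i)_{i\le3}.
\end{equation}
Thus $\Row_i=\partial_{y_i}$ and $\Col_i=\partial_{y_i'}$.

Fix a smooth $\varpi\ge0$ of the variables $(r_1,r_2,r_3,\sigma_1,\sigma_2,\sigma_3,\sigma_1',\sigma_2')$, supported in a small neighbourhood of $(\frac12,0,-\frac12,0,-1,0,0,0)$ and positive at that point. There $\det(1,\sigma_i,r_i)=1$. The eight variables describe a triangle in the projective plane, with a point other than a vertex marked on each of the first two sides. The group $G$ acts simply transitively on such figures. Hence $J=\int_G\varpi(g(\Xi,V))\,dg$ is the same for all of our pairs $(\Xi,V)$.

Suppose that $g_{12},g_{21},g_{23},g_{32}$ are at most $\epsilon/\sqrt T$ in modulus and that the other entries of $g$ are within $\epsilon$ of the identity. Then $g$ moves the eight variables by $O(\epsilon)$. So $J\gg T^{-2}$. By unfolding, the sum in Theorem 2 equals
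\begin{equation}\label{unfold}
\frac1J\int_{G/\Gamma}\sum_{\Xi,V}\rho(\bm,\bn,d)\,\big(\mathcal K(\varpi w)\big)\big(g(\Xi,V)\big)\,dg,
\end{equation}
where the sum is over all triples of integral flags.

On the support of $\varpi$, \eqref{pair} gives
$$\frac mn=\frac{1+\sigma_1's_{13}/T}{1+\sigma_1's_{12}/T}\cdot\frac{1+\sigma_2's_{12}/T}{1+\sigma_2's_{23}/T}\cdot\frac{1+\sigma_3's_{23}/T}{1+\sigma_3's_{13}/T},$$
where we allow $\sigma_3'=\infty$. Here $s_{23}$ is near $-2$ and $s_{13}$ is near $0$. So $\sigma_3'\ll Z$ on the support of $\varpi w$, and then all $y_i,y_i'$ lie in $[Z^{-C},Z^C]$ by \eqref{pair}. Hence $\varpi w$ is a smooth function of the fifteen coordinates with $\|\varpi w\|\ll Z^C\|w_0\|$.

Expand $\varpi w$ in a Fourier series on a slightly larger box and multiply by cut-offs in each variable. At a cost of $Z^C\|w_0\|$, this replaces $\varpi w$ by a product $\prod_i\varphi_i(r_i)F_i(\sigma_i,\sigma_i',y_i,y_i')$ of functions of norm at most $1$. Write each integral flag as $(s\xi,s'v)$ with $s,s'\ge1$ and $\xi,v$ primitive, and fix the classes of $s,s',\xi,v$ modulo $R$. The sum in \eqref{unfold} now factors into three sums shaped like $\theta$, with
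$$f_0=\sum_{s,s'}\big((\partial_y+1)(\partial_{y'}+1)F_i\big)(\sigma,\sigma',sy,s'y').$$
This vanishes if $y$ or $y'$ exceeds $Z^C$. The function being summed has integral zero in $y$ and in $y'$. So Poisson summation shows that $f_0$ and its derivatives are $\ll_jZ^{O_j(1)}(yy')^j$ for any fixed $j$.

Apply Theorem 3 to the pieces of a dyadic partition in $y,y'$, taking $j$ large enough for the bounds to be summable. Each of the three sums has $L^3$ norm $\ll Z^CT^{(2-\kappa)/3}$. H\"older's inequality now bounds \eqref{unfold} by $\|w_0\|Z^CT^{4-\kappa}$. \qed

\section{A third moment on the space of lattices}
Normalize $\|\varphi\|=\|f_0\|=1$. Let $H\cong SL_2(\R)$ be the subgroup of $G$ acting on the first and third coordinates. It contains
$$u(r)=\begin{pmatrix}1&0&r\\0&1&0\\0&0&1\end{pmatrix},\qquad a(T)=\operatorname{diag}(T^{1/2},1,T^{-1/2}),\qquad h_r=a(T)u(r).$$
Note that $u(s)h_r=h_{r+s/T}$. Let $P_1$ and $P_2$ be the stabilizers in $G$ of the column $e_2$ and of the row $e_2^t$. Each has the form $H\ltimes\R^2$.

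We quote three results.

\smallskip\noindent\emph{Mixing.} Let $P$ be $G$, $P_1$ or $P_2$, and let $F_1,F_2$ have mean zero on $P/(P\cap\Gamma(R))$. Suppose that their derivatives along $H$ of order at most $2$ have $L^2$ norm at most $1$. Then, uniformly in $R$,
\begin{equation}\label{mix}
\int F_1(u(s)p)\overline{F_2(p)}\,dp\ll\begin{cases}(1+|s|)^{-1+\epsilon}&(P=G),\\(1+|s|)^{-1/3}&(P=P_1,P_2).\end{cases}
\end{equation}
Indeed, a unitary representation of $H\ltimes\R^2$ without $\R^2$-fixed vectors is tempered on $H$ [HT, Ch.~V, \S3]. For $P=G$ there are no such vectors, by Moore's ergodicity theorem. Otherwise they are functions on a congruence quotient of $SL_2(\R)$, where Selberg's eigenvalue bound $3/16$ applies.

\smallskip\noindent\emph{Non-divergence} [KM, Theorem 5.2]. Let $g_1,g_2\in G$. Suppose that every non-zero vector of the lattice $g_1u(r)g_2\Z^3$, and of its dual, has length at least $1$ for some $r\in[-3,3]$. Then the $r\in[-3,3]$ for which one of these two lattices has a non-zero vector shorter than $\beta$ have measure $O(\beta)$.

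\smallskip\noindent\emph{Equidistribution.} We need only the following weakened form of [Y, Theorem 1.3], with the first two coordinates exchanged. Let $Y$ be large. Suppose that for $Y^{-1/5}\le s\le Y^{1/5}$ neither the lattice $\operatorname{diag}(s^{-1},s^2,s^{-1})g\Z^3$ nor its dual has a non-zero vector shorter than $Y^{-1/10}$. Then, for $F\in C_c^\infty(G/\Gamma)$,
\begin{equation}\label{yang}
\int_{-1/2}^{1/2}F(a(Y)u(r)g)\,dr=\int F\,d\mu+O\big(Y^{-\kappa_0}\mathcal S(F)\big).
\end{equation}
Here $\mu$ is the invariant probability measure, $\mathcal S$ is a fixed Sobolev norm, and $\kappa_0>0$ is absolute.

\subsection{Some lemmas}
Fix a smooth $\varphi_0$ of integral $1$ supported in $[-1,1]$. Let $E(g)$ be the sum defining $\theta(g)$, with $T=1$ and $\varphi=\varphi_0$.

\begin{lemma}
The function $E$ and its derivatives of bounded order are $\ll Z^C$, and $E$ is supported on lattices with no non-zero vector shorter than $Z^{-C}$. We have
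\begin{equation}\label{orbit}
\theta(g)=T\int\varphi(r)E(h_rg)\,dr+O(Z^C).
\end{equation}
For $g_0\in G$, $\gamma\in\Gamma$ and $P=G,P_1,P_2$, the function $E(g_0p\gamma)$ has mean zero on $P/(P\cap\Gamma(R))$.
\end{lemma}

Let $Y=T^{\eta_0}$, with $\eta_0>0$ a small absolute constant. Let $\mathcal E$ be the set of $g\in G/\Gamma(R)$ for which $g\Z^3$ or its dual has a non-zero vector in the box
\begin{equation}\label{box}
|v_1|,|v_3|\le Y/\sqrt T,\qquad|v_2|\le Y.
\end{equation}

\begin{lemma}
We have $\int_{\mathcal E}|\theta|^2\ll Z^CT/Y$.
\end{lemma}

\begin{lemma}
There is an absolute $\kappa_1>0$ such that $\theta(g)\ll Z^CT^{1-\kappa_1}$ for $g\notin\mathcal E$.
\end{lemma}

\subsection{Proof of Theorem 3}
Lemma 1 gives $\theta\ll Z^CT$. Together with \eqref{mix} it gives
$$\int_{G/\Gamma(R)}|\theta|^2\ll Z^CT^2\int_{-1}^1\int_{-1}^1(1+T|r-r'|)^{-1+\epsilon}\,dr\,dr'\ll Z^CT^{1+\epsilon}.$$
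By Lemmas 2 and 3, therefore, $\int|\theta|^3\ll Z^C(T^2/Y+T^{2-\kappa_1+\epsilon})$. \qed

\subsection{Proof of first lemma}
Suppose that a unimodular lattice has a primitive flag with $Z^{-C}\le|\xi|,|v|\le Z^C$. A lattice vector outside the kernel of $\xi$ has length at least $1/|\xi|$. One inside the kernel, but not a multiple of $v$, has length at least $|\xi|/|v|$. So the lattice has no non-zero vector shorter than $Z^{-C}$, and likewise its dual. It therefore has $O(Z^C)$ such flags. This proves the first sentence.

Take a flag with coordinates $(r,\sigma,\sigma',y,y')$. Its image under $h_{r_0}$ has coordinates $(T(r-r_0),\sigma,\sigma',y,y')$ with respect to $T=1$. So the main term of \eqref{orbit} is $\theta$ with $\varphi$ replaced by its convolution with $T\varphi_0(Tr)$. This differs from $\varphi$ by $O(1/T)$. Each $r$-interval of length $1/T$ contains $O(Z^C)$ contributing flags, and \eqref{orbit} follows.

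By unfolding, the mean of $E(g_0p\gamma)$ is an absolutely convergent sum of integrals of the $g_0$-translate of $\varphi_0f$ over $P$-orbits of flags, taken with invariant measures. The operators $\partial_y$ and $\partial_{y'}$ generate the dilations of $\xi$ and of $v$, which commute with $G$. For $P=P_1$ there are three kinds of orbit.
\begin{itemize}
\item The flags with $\xi e_2$ equal to a non-zero constant. For fixed $\xi$, the vector $v$ ranges over a plane with Lebesgue measure. The integral vanishes on the image of $\partial_{y'}+2$.
\item The flags with $\xi=c\,e_2\wedge v$, for a constant $c$. The measure is Lebesgue measure on $v\in\R^3$. The integral vanishes on the image of $\partial_y+\partial_{y'}+3$.
\item The flags with $v=c\,e_2$. Now $\xi$ ranges over a plane, and the integral vanishes on the image of $\partial_y+2$.
\end{itemize}
These are the three factors of $\mathsf K$. The case $P=P_2$ is symmetrical. For $P=G$ there is one orbit, and the first argument applies to it. \qed

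\subsection{Proof of second lemma}
We treat the lattices having a primitive vector in \eqref{box}, and may suppose that $v_2>0$. The dual lattices are treated in the same way with $P_2$ for $P_1$.

Let $g_v\in G$ have columns $v_2^{-1/2}e_1$, $v$, $v_2^{-1/2}e_3$. Unfolding the sum over primitive vectors bounds the integral by
$$Z^C\max_{\gamma\in\Gamma}\int\!\!\int_{P_1/(P_1\cap\Gamma(R))}|\theta(g_vp\gamma)|^2\,dp\,dv,$$
with $v$ in \eqref{box}. The part with $v_2<Y^{-3}$ has volume $O(1/(YT))$. It contributes $O(Z^CT/Y)$, because $\theta\ll Z^CT$.

For the rest, note that $h_rg_v=g_{h_rv}h_r$ and that $|h_rv|\ll Y$ for $|r|\le1$. So the functions $E_r(p)=E(g_{h_rv}p\gamma)$ have derivatives $\ll(ZY)^C$, and they have mean zero by Lemma 1. Also
$$\theta(g_vp\gamma)=T\int\varphi(r)E_r(h_rp)\,dr+O(Z^C).$$
By \eqref{mix} the integral over $p$ is $\ll(ZY)^CT^{5/3}$. The box has volume $O(Y^3/T)$, so this part contributes $O((ZY)^CT^{2/3})$. That suffices if $\eta_0$ is small enough. \qed

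\subsection{Proof of third lemma}
Let $g\notin\mathcal E$ and put $g_r=a(T/Y)u(r)g$. Every non-zero $v\in g\Z^3$ satisfies $\max_{|r|\le3}|h_rv|\ge Y$, and similarly for the dual lattice. For $Y^{-1/5}\le s\le Y^{1/5}$, the matrix $\operatorname{diag}(s^{-1},s^2,s^{-1})a(Y)^{-1}$ and its inverse have norm at most $Y^{7/10}$. So non-divergence applies to the lattices $\operatorname{diag}(s^{-1},s^2,s^{-1})g_r\Z^3$.

Letting $s$ run over powers of $2$, we find that $g_r$ satisfies the hypothesis of \eqref{yang} outside a set of $r\in[-3,3]$ of measure $O(Y^{-1/10}\log Y)$. Since $a(Y)u(r')g_r=h_{r+r'Y/T}\,g$, integration over $r$ gives, for $F\ge0$ and some absolute $\kappa_2>0$,
\begin{equation}\label{upper}
\int_{-1}^1F(h_rg)\,dr\ll\int F\,d\mu+Y^{-\kappa_2}\big(\mathcal S(F)+\sup F\big).
\end{equation}

For $1\le T_0\le Y$ put
$$E_1(g)=\frac1{T_0}\int_0^{T_0}E(u(s)g)\,ds,\qquad F(g)=\sum_{\gamma\in\Gamma/\Gamma(R)}|E_1(g\gamma)|^2.$$
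Then $F\in C_c^\infty(G/\Gamma)$. By Lemma 1 and \eqref{mix} we have $\mathcal S(F)+\sup F\ll(ZT_0)^C$ and $\int F\,d\mu\ll Z^CT_0^{-1/2}$. Replacing $E$ by $E_1$ in \eqref{orbit} costs $O(Z^CT_0)$, as $\varphi$ is smooth. By Cauchy's inequality and \eqref{upper},
$$|\theta(g)/T|^2\ll Z^C\big(T_0^{-1/2}+T_0^CY^{-\kappa_2}\big).$$
Take $T_0$ to be a small power of $Y$. \qed

\section{Preliminary reductions}
We return to $L$-functions. A \emph{weight} is a smooth function $W(\bm,\bn,q,t)$, with bounded logarithmic derivatives of each order, supported where $m_i\asymp M_i$, $n_i\asymp N_i$, $q\asymp Q$ and $t\asymp T$. All of these sizes are $T^{O(1)}$, and $Q\ge\sqrt T$. Put
$$\Omega(\bm,\bn,q)=\frac1{\sqrt{mn}}\int W\Big(\frac nm\Big)^{it}dt,\qquad S(W)=\sum_q\sums_{\chi\bmod q}\sum_{\bm,\bn}\chi(m)\overline\chi(n)\Omega(\bm,\bn,q).$$
Integration by parts shows that $\Omega$ is negligible unless $|m/n-1|\le T^{-1+\epsilon}$.

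Let $\chi^*$ be the primitive character inducing $\chi$, and let
$$\mathfrak M(\ell,T_1)=1+\frac1{\phi(\ell)}\sum_{\chi\bmod\ell}\int_{-T_1}^{T_1}|L(\tfrac12+it,\chi^*)|^6dt.$$
Grouping by conductor in \eqref{LS} gives, for $K,T_1\ge1$,
\begin{equation}\label{LS2}
\sum_{\ell\le K}\mathfrak M(\ell,T_1)\ll(KT_1)^\epsilon\big(KT_1+K^{1/2}T_1^{3/2}\big).
\end{equation}

Fix $r,\ell\le T^{O(1)}$, a class $a$ prime to $\ell$, and positive integers $m_i^0,n_i^0$. Write $m_i=m_i^0m_i'$ and $n_i=n_i^0n_i'$. Then
\begin{equation}\label{prog}
\sum_{\substack{(m'n',r\ell)=1\\m'\equiv an'\bmod\ell}}\Omega(\bm,\bn,q)\ll T^\epsilon\,\frac{\mathfrak M(\ell,CT)}{\sqrt{m^0n^0}}.
\end{equation}
To see this, detect the congruence with characters and apply Mellin inversion in the six variables. Move the $L$-functions to the critical line; the residues are negligible because $t\asymp T$. The missing Euler factors cost $T^\epsilon$, and H\"older's inequality gives \eqref{prog}. In the same way $S(W)\ll T^\epsilon\mathcal T$.

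Next we record the symmetry. Let $\fq=qt/2\pi$, and let the functional equation be $L(s,\chi)=\mathcal X(s)L(1-s,\overline\chi)$. For $z\in\mathbb C^6$ with bounded real parts and $|z|\le T^{1/3}$, Stirling's formula gives
\begin{multline}\label{sym}
\prod_{i\le3}\fq^{z_i/2}L(\tfrac12+z_i+it,\chi)\prod_{i>3}\fq^{-z_i/2}L(\tfrac12-z_i-it,\overline\chi)\\
=\mathcal X(\tfrac12+it)^{-3}\prod_{i=1}^6\fq^{z_i/2}L(\tfrac12+z_i+it,\chi)\cdot\Big(1+O\Big(\frac{1+|z|^2}T\Big)\Big).
\end{multline}
Regard $W$ as a function of $q$, $t$ and
$$\lambda_i=\log(m_i/\sqrt\fq),\qquad\lambda_{3+i}=-\log(n_i/\sqrt\fq)\qquad(i\le3).$$
Fourier inversion in $\lambda$ expresses $S(W)$ through the left side of \eqref{sym}, with $z$ imaginary. Hence \emph{permuting the $\lambda_i$ in $W$ changes $S(W)$ by $O(T^{-1+\epsilon}\mathcal T)$.}

Let $\nabla_i=\partial/\partial\lambda_i$. For each of the twenty three-element sets $I\subset\{1,\dots,6\}$ define, in the variables $(\lambda,q,t)$,
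$$\D_I=\partial_q+2-\tfrac12\sum_{i\in I}\nabla_i+\tfrac12\sum_{i\notin I}\nabla_i.$$
Also put
$$\Delta=\prod_{i\ne j}(\nabla_i-\nabla_j)(\nabla_i-\nabla_j+1),\qquad\D=\Delta\prod_I\D_I(\D_I-1).$$
The operator $\D$ is symmetric in $\lambda$. Let $I_0=\{1,2,3\}$. If $I=(I_0\setminus U)\cup(3+V)$, then in the original variables
\begin{equation}\label{DI}
\D_I=\partial_q+2+\sum_{i\in U}\partial_{m_i}+\sum_{j\in V}\partial_{n_j},\qquad\nabla_i-\nabla_{3+j}=\partial_{m_i}+\partial_{n_j}.
\end{equation}
So there is one operator $\D_I$ for each swap in the recipe. The next two sections prove the following.

\begin{proposition}
There is an absolute $\delta_1>0$ such that $S(\D W)\ll Q^2T^{1-\delta_1}$ for every weight with $Q\ge T^{1-\delta_1}$.
\end{proposition}

\section{Multiplicities}
When $(d,m)>1$, a solution of $d\mid m-n$ may be counted several times by $\omega$. The following lemma removes this multiplicity, together with the conditions of primitivity and coprimality.

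\begin{lemma}
Let $\omega_*(x,d)$ be either $\omega(x,d)$ or the indicator of $d\mid m-n$. For $1\le D\le T^{1/10}$,
$$S(W)=\sum_{b,c,e\le D}\frac{\mu(b)\mu(c)\mu(e)}eS_{b,c,e}+O(T^\epsilon D^{-1/2}\mathcal T),$$
where
$$S_{b,c,e}=\sum_{\substack{\bm,\bn,d\\ [b,e]\mid d,\ b\mid m,\ (mn,c)=1}}\omega_*(x,d)\,d\,\Omega(\bm,\bn,cd).$$
\end{lemma}

\begin{proof}
Orthogonality gives
$$S(W)=\sum_{c,d}\mu(c)\phi(d)\sum_{(mn,cd)=1,\ d\mid m-n}\Omega(\bm,\bn,cd).$$
By \eqref{prog} and \eqref{LS2}, each $c$ contributes $O(T^\epsilon c^{-3/2}\mathcal T)$, even with absolute values around the inner sum. So we may restrict to $c\le D$, and to $e\le D$ in $\phi(d)=d\sum_{e\mid d}\mu(e)/e$. By \eqref{one}, the conditions $(mn,d)=1$ and $d\mid m-n$ are detected by $\omega_*(x,d)\sum_{b\mid(d,m)}\mu(b)$. It remains to discard $b>D$.

Group those terms by the product $r>D$ of the primes dividing $(d,m)$. It is enough to show that each $(c,e,r)$ contributes $O(T^\epsilon(cr)^{-3/2}\mathcal T)$. Fix the largest divisors $d^0,m_i^0,n_i^0$ of $d,m_i,n_i$ composed of primes dividing $r$, and write $d=d^0d'$. There are $O(T^\epsilon)$ choices. In any non-zero term $r$ divides $d^0$, $m^0$ and $n^0$.

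Let $g_2$ be the corresponding part of the greatest common divisor of the $2\times2$ minors of $x$. The minors are monomials, so $g_2$ is fixed by our choices. They include $\pm m_im_j$ and $\pm n_in_j$ for $i\ne j$, whence
\begin{equation}\label{minor}
rg_2\mid m^0,\qquad rg_2\mid n^0.
\end{equation}

At the primes dividing $r$, the group $\Z^3/x\Z^3$ is the product of a cyclic group and a group $A_0$ of order $g_2$ with at most two generators. A subgroup of index $d^0$ is determined by its intersection $B_0$ with $A_0$ and by an element of $A_0/B_0$. The group $A_0$ has at most $\sigma(j)=\sum_{i\mid j}i$ subgroups of index $j$. So, by duality,
$$\omega_*(x,d^0)\le\sum_{B_0}|A_0/B_0|=\sum_{B_0}|B_0|\le g_2\sum_{j\mid g_2}\frac{\sigma(j)}j\ll T^\epsilon g_2.$$
By the theory of elementary divisors, $\omega_*(x,d^0)$ depends only on our choices and on $(m-n,d^0g_2)$. It is therefore a combination of the conditions $j\mid m-n$, for $j\mid d^0g_2$, with coefficients $O(T^\epsilon g_2)$.

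Such a condition is either impossible or says that $m'\equiv an'$ modulo $j'=j/(j,m^0,n^0)$, for some unit $a$. By \eqref{minor}, $j'\mid d^0/r$. The remaining factor $\omega_*(x,d')$ is the indicator of $d'\mid m-n$, and $(d',m)=1$. So \eqref{prog} applies with $\ell=j'd'\ll Q/cr$. Summing over $d'$ and using \eqref{minor} and \eqref{LS2}, we get
$$\ll T^\epsilon\frac Qc\frac{g_2}{\sqrt{m^0n^0}}\sum_{\ell\ll Q/cr}\mathfrak M(\ell,CT)\ll T^\epsilon(cr)^{-3/2}\mathcal T.\qedhere$$
\end{proof}

\section{The off-diagonal terms}
We now prove Proposition 1. Choose positive constants $\eta,\eta_1,\delta_1$, with $\eta$ small in terms of the constants of Theorem 2 and each of the others small in terms of its predecessor. Take $D=T^{\eta_1}$. Since $\mathcal T\ll Q^2T^{1+\delta_1/2}$, the errors from Lemma 4 and from permuting the $\lambda_i$ are acceptable.

We may therefore assume that the support of $W$ contains a point with $\lambda_1\le\dots\le\lambda_6$. We may also assume that $M_i,N_i\gg1$ and that $X:=M_1M_2M_3\asymp N_1N_2N_3$, since otherwise the sum is empty or negligible. Then $\sum\lambda_i=O(1)$ and
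$$X^2\asymp(QT)^3e^{\lambda_1+\lambda_2+\lambda_3-\lambda_4-\lambda_5-\lambda_6}\le(QT)^3e^{\lambda_1-\lambda_6}.$$
If $Q\ge T^{1+2\eta}$ or $\lambda_6-\lambda_1\ge4\eta\log T$, it follows that $X\ll Q^2T^{1-\eta}$. Otherwise $Q$ and all $M_i,N_i$ are $T^{1+O(\eta)}$. In the two subsections below, $\Omega$ and $S_{b,c,e}$ are formed from $\D W$ unless stated otherwise.

\subsection{The case where $X\ll Q^2T^{1-\eta}$}
Take $\omega_*$ to be the indicator of $d\mid m-n$. The factor $\D_{I_0}=\partial_q+2$ gives $\int q\,\Omega\,dq=0$. So the terms with $m=n$ are negligible, by Poisson summation in $d$.

In the other terms write $m-n=dk$. Fix $k$, and put $\ell=[b,e]|k|$ and $T_1=cX/(Q|k|)$. Then $|m/n-1|\asymp1/T_1$, so we may assume that $T_1\ge T^{1-\epsilon}$. With $\nu=T_1\log(m/n)$ we have $d=n(\exp(\nu/T_1)-1)/k$ and
$$\sqrt{mn}\,d\,\Omega(\bm,\bn,cd)=d\int\D W(\bm,\bn,cd,t)\exp(-it\nu/T_1)\,dt.$$
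View the right side as a function of seven independent variables $\bm,\bn,\nu$. It is supported on $|\nu|\asymp1$. Fourier inversion in $\nu$ gives
$$d\,\Omega(\bm,\bn,cd)=\frac{QT}{T_1\sqrt{mn}}\int\Theta_\tau(\bm,\bn)\Big(\frac nm\Big)^{i\tau}d\tau.$$
Here $\Theta_\tau$ has bounded logarithmic derivatives, and the range $|\tau|>T_1T^\epsilon$ is negligible.

For fixed $\nu$ the variable $d$ is proportional to $n$. So by \eqref{DI} the nine one-swap factors of $\D$ act on $\Theta_\tau$ as $\partial_{m_i}+\partial_{n_j}+1$. Hence the Mellin transform of $\Theta_\tau$, in variables $s_i,s_j'$, is divisible by $\prod_{i,j}(1-s_i-s_j')$.

The conditions of summation are now $\ell\mid m-n$, $b\mid m$ and $(mn,c)=1$. Fix the parts $m_i^0,n_i^0$ composed of primes dividing $\ell$, in one of $O(T^\epsilon)$ ways. If the conditions can be met, they become $(m'n',c\ell)=1$ and $m'\equiv an'\bmod\ell'$, where $\ell'=\ell/(\ell,m^0,n^0)$. Detecting the congruence with characters produces the factor $(m^0n^0)^{-1/2}/\phi(\ell')\ll T^\epsilon/\ell$. It multiplies Mellin integrals of
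$$\prod_iL(\tfrac12+s_i+i\tau,\chi)\prod_jL(\tfrac12+s_j'-i\tau,\overline\chi),$$
with the Euler factors at $c\ell$ removed.

Move the contours to the imaginary axis. The principal character has poles at $s_i=\frac12-i\tau$ and $s_j'=\frac12+i\tau$. Once a residue is taken in some $s_i$, the factors $1-s_i-s_j'$ cancel the poles in every $s_j'$, and conversely. So each residue term is $O(T^\epsilon\sqrt X)$, and is negligible unless $|\tau|\le T^\epsilon$. The contribution of $k$ is thus
$$\ll T^\epsilon\frac{QT}{T_1}\Big(\mathfrak M(\ell,T_1T^\epsilon)+\frac{\sqrt X}\ell\Big).$$
Sum over dyadic ranges of $|k|\le T^\epsilon cX/(QT)$ by \eqref{LS2}. This gives
$$S_{b,c,e}\ll T^\epsilon D^3\big(X+T\sqrt{QX}+Q\sqrt X\big)\ll D^3Q^2T^{1-\eta/4},$$
which remains acceptable after summing over $b,c,e$.

\subsection{The case where all sizes are $T^{1+O(\eta)}$}
Take $\omega_*=\omega$. To any weight $W'$ of these sizes, with its own $\Omega'$, attach $w=d\,\Omega'(\bm,\bn,cd)$. With negligible error we insert a smooth cut-off to $|T\log(m/n)|\le T^\eta$; it commutes with $\mathcal K$. Then $w$ has the form required in Theorem 2, with $Z=T^{O(\eta)}$ and $\|w_0\|\ll T^{-1+O(\eta)}$.

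Let $m_j,n_k$ be the variables in column $i$. Allowing for the factor $d/\sqrt{mn}$, we see from \eqref{DI} that operators on $w$ correspond to operators on $W'$ as follows:
\begin{itemize}
\item $\Row_i+2$ and $\Row_i+1$ correspond to $\D_I$ and $\D_I-1$, with $U=V=\{i\}$;
\item $\Col_i+1$ and $\Col_i+2$ correspond to $\nabla_j-\nabla_{3+k}$ and $\nabla_j-\nabla_{3+k}+1$;
\item $\Row_i+\Col_i+3$ corresponds to $\D_I$, with $U=\{i,j\}$ and $V=\{i,k\}$.
\end{itemize}
These are fifteen distinct factors of $\D$. Let $W'$ be the result of applying the remaining factors to $W$. Then $S_{b,c,e}$ is the sum in Theorem 2, with $R=bce$. So it is $\ll T^{3-\kappa+O(\eta)}$, while $Q^2T=T^{3+O(\eta)}$. This proves Proposition 1. \qed

\section{Poles}
It remains to undo $\D$ and so recover the main terms.

\subsection{Reduction to the diagonal}
By \eqref{DI}, $e^{s\D_I}W$ is $e^{2s}$ times a dilate of $W$. For $s\ll\log T$ that dilate is a weight with $Qe^{-s}$ in place of $Q$.

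We first remove the factors $\D_I-1$. Let $\mathcal P$ be a product of factors of $\D$, and suppose that $S((\D_I-1)\mathcal PW)\ll Q^2T^{1-\delta'}$ for all weights with $Q\ge T^{1-\delta'}$. We have
$$\mathcal PW=e^{s_0(\D_I-1)}\mathcal PW-\int_0^{s_0}(\D_I-1)\mathcal Pe^{s(\D_I-1)}W\,ds.$$
Take $e^{s_0}=T^{\delta'/2}$ and $Q\ge T^{1-\delta'/10}$. The integral contributes $O(Q^2T^{1-\delta'})$ to $S(\mathcal PW)$. By the trivial bound, the first term contributes $\ll T^\epsilon e^{-s_0/2}\mathcal T\ll Q^2T^{1-\delta'/10}$. After twenty steps we have, for some $\delta_2>0$,
$$S\Big(\Delta\prod_I\D_IW\Big)\ll Q^2T^{1-\delta_2}\qquad(Q\ge T^{1-\delta_2}).$$

From now on let $\mathcal P=\Delta\prod_{I\ne I_0}\D_I$. Integrating the last bound along the flow of $\D_{I_0}$ gives, for $0\le s_0\ll\log T$,
$$S(\mathcal PW)=S(e^{-s_0\D_{I_0}}\mathcal PW)+O(Q^2T^{1-\delta_2+\epsilon}).$$
This flow increases $q$ and leaves $\bm,\bn$ alone. Suppose that $Q\le T^2$ and $M_i,N_i\ll T^4$, and take $Qe^{s_0}=T^{100}$. For $m\ne n$ we have $|\sum^*\chi(m)\overline\chi(n)|\le|m-n|$, so those terms contribute $O(1)$ on the right.

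Let $S_0$ denote the part of $S$ with $m=n$. The series $\sum_{(q,m)=1}\phi^*(q)q^{-w}$ is $\zeta(w-1)$ times a function that is holomorphic and $\ll m^\epsilon$ for $\Re w\ge1+\epsilon$. The residue at $w=2$ is invariant under the flow, so the flow changes $S_0$ by $O(QT^{1+\epsilon})$. Therefore
\begin{equation}\label{diag}
S(\mathcal PW)=S_0(\mathcal PW)+O(Q^2T^{1-\delta_2+\epsilon}).
\end{equation}

\subsection{Proof of Theorem 1}
We may assume $\Lambda\le T^{1/10}$, since otherwise the error term exceeds both sides. Put
$$z=(\alpha_1,\alpha_2,\alpha_3,-\beta_1,-\beta_2,-\beta_3),\qquad\gamma_I=\tfrac12\sum_{i\in I}z_i-\tfrac12\sum_{i\notin I}z_i.$$
Let $\mathcal M[\Psi]$ be $I_{A,B}$ with $\fq^{\gamma_{I_0}}$ inserted in the integrand, and let
$$\mathcal R_I[\Psi]=\sum_q\Psi\Big(\frac qQ\Big)\phi^*(q)\int\psi\Big(\frac tT\Big)\fq^{\gamma_I}\mathcal B_q\big(\{z_i\}_{i\in I},\{-z_i\}_{i\notin I}\big)\,dt.$$
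Then $\mathcal R=\sum_I\mathcal R_I$ is $\mathcal R_{A,B}$ with the same factor inserted. It is symmetric in $z$ and has at most simple poles on the hyperplanes $z_i=z_j$, so it is holomorphic. Put
$$\Psi_I=\prod_{J\ne I}(\partial+2+\gamma_J)\Psi,\qquad\Delta(z)=\prod_{i\ne j}(z_i-z_j)(z_i-z_j+1).$$
Write $\approx$ for equality up to $O(\Lambda^CQ^2T^{1-\delta_2+\epsilon})$.

A dyadic partition of unity allows us to apply \eqref{diag} to
$$W=e^{-z\cdot\lambda}\,\Psi(q/Q)\psi(t/T)\prod_i\Upsilon(m_i/T^4)\Upsilon(n_i/T^4).$$
Only boundedly many derivatives of the weights have been used, so the loss is $\Lambda^C\log^6T$. Since $qt\ll T^3$, each sum cut off by $\Upsilon$ equals its $L$-function up to a negligible error. It is itself negligible if $\Upsilon$ has been differentiated. Hence $S(\mathcal PW)\approx\Delta(z)\mathcal M[\Psi_{I_0}]$.

In $S_0(\mathcal PW)$, insert the Mellin integrals for the six factors $\Upsilon$. The sum over $m=n$ gives $\mathcal B_q$ with the Mellin variables added to the shifts. It is multiplied by $\Delta$ at the same point, which cancels its poles. Move the contours to real part $-\frac1{10}$. Every term except the sixfold residue at $0$ gains a factor $T^{-2/5}$. Thus $S_0(\mathcal PW)\approx\Delta(z)\mathcal R_{I_0}[\Psi_{I_0}]$.

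By \eqref{sym}, $\mathcal M$ is symmetric in $z$ up to an acceptable error. So for every $I$,
$$\Delta(z)\mathcal M[\Psi_I]\approx\Delta(z)\mathcal R_I[\Psi_I].$$
Now let $J\ne I$. The series $\sum_q\phi^*(q)\mathcal A_qq^{\gamma_J-w}$ is $\zeta(w-\gamma_J-1)$ times an Euler product that converges absolutely for $\Re w\ge\frac32$. The Mellin transform of $\Psi_I$ vanishes at the pole $w=2+\gamma_J$, so $\Delta(z)\mathcal R_J[\Psi_I]\approx0$. Hence $\Delta(z)(\mathcal M-\mathcal R)[\Psi_I]\approx0$ for every $I$.

Lagrange interpolation gives $\Psi=\sum_I\Psi_I/\prod_{J\ne I}(\gamma_J-\gamma_I)$. Therefore
$$\Delta(z)\prod_{I\ne J}(\gamma_I-\gamma_J)\cdot(\mathcal M-\mathcal R)[\Psi]\approx0.$$
Every linear factor here is non-constant on the line $z+s(1,2,4,8,16,32)$. So there is a circle $|s|=s_1$, with $s_1\asymp1/\log T$, on which all of them are $\gg1/\log T$. The maximum principle gives $\mathcal M[\Psi]\approx\mathcal R[\Psi]$.

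Finally, this estimate depends only on $\|\Psi\|$ and $\|\psi\|$. Multiply $\Psi(y)$ and $\psi(y)$ by $y^{-\gamma_{I_0}}$ and divide by $(QT/2\pi)^{\gamma_{I_0}}$. This gives Theorem 1 with $\delta=\delta_2/2$. \qed

\subsection{Conclusion}
The symmetry of the shifts and the divisor switch account for every range except the one in which all six variables have size about $\sqrt{QT}$. In that range the Type II splitting turns the correlation into a triple product on $SL_3(\R)/SL_3(\Z)$. Mixing alone bounds the product as well as the large sieve does, and effective equidistribution supplies the saving.

Square-root cancellation would suggest the exponent $\frac32+\epsilon$ in Theorem 3. An explicit step toward it would give an explicit value of $\delta$.

\end{document}
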